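\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
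\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wM}{\widetilde{\mathcal M}}
\DeclareMathOperator{\HHH}{HHH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}

\title[Hilbert schemes compute Khovanov-Rozansky homology]{Hilbert schemes of plane curve singularities compute Khovanov-Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the homological form of the Oblomkov-Rasmussen-Shende conjecture. For every reduced plane curve singularity, the Betti numbers of the nested punctual Hilbert schemes are the graded dimensions of the Khovanov-Rozansky homology of its link. The result covers all three gradings and any number of branches, and it requires no cell decomposition, parity or purity.
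\end{abstract}
\maketitle

\section{Introduction}

The rational $q,t$-Catalan series $c_{M,N}(q,t)$ counts the cofinite subsets of $\Z_{\ge0}$ that are stable under adding $M$ and $N$. It has two very different meanings. For coprime $M,N$ these subsets, up to shift, label the cells of the compactified Jacobian of the singularity $x^M=y^N$ \cite{GM}. For all $M,N$, Gorsky, Mazin and Vazirani \cite{GMV} matched the series with the recursion of Hogancamp and Mellit \cite{HM} for the Khovanov-Rozansky homology of the link of this singularity. The agreement was established by computing both sides. Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that it persists for all plane curve singularities.

Let $C=\{f=0\}$ be a reduced curve germ at $0\in\C^2$, with multiplicity $n$, delta invariant $\delta$ and $c$ branches. Its link is the closure of a positive braid $\beta$ with $n$ strands and $\ell=2\delta+n-c$ crossings. Let $\mathfrak m\subset\cO_C$ be the maximal ideal. The nested punctual Hilbert scheme is the variety of pairs of ideals
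$$
C^{[l]}_m=\{I\supset I'\supset\mathfrak mI:\ \dim\cO_C/I=l,\ \dim I/I'=m\}.
$$
Write $\HHH^{m,h,l}(\beta)$ for the Khovanov-Rozansky homology in Hochschild degree $m$, homological degree $h$ and polynomial degree $l$; see Definition \ref{def:HHH}. Our goal is the following theorem.

\begin{theorem}\label{thm:main}
For every reduced plane curve singularity $C$ and all $k,l,m$,
$$
\dim H^k\big(C^{[l]}_m,\C\big)=\dim\HHH^{\,m,\ \ell-k-m(m-1),\ l}(\beta).
$$
\end{theorem}

This is the conjecture in its homological form, as it is stated for $m=0$ in \cite{HJO}; see also \cite{GKS}. The formula printed in \cite[Conjecture 2]{ORS} has weight polynomials in place of Poincar\'e polynomials. By Theorem \ref{thm:main}, that version holds for $C$ exactly when the two polynomials agree for every $C^{[l]}_m$. This is a purity question, and we make no claim about it.

Maulik \cite{Mau} proved the equality of Euler characteristics for all $C$. The graded statement was known for special families, notably for $x^M=y^N$ with $M,N$ coprime by recent work of Kivinen \cite{Kiv2}. Partial results for curves with two Puiseux pairs are in \cite{GMO}.

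The proof computes neither side. In Section \ref{sec:braid} we express $\HHH$ through the Hodge structure of a braid variety, following Webster-Williamson \cite{WW}, Galashin-Lam \cite{GL} and Trinh \cite{Tri1}. We prove a Lefschetz property by Mellit's method \cite{Mel}, and deduce a symmetry modeled on that of Gorsky-Hogancamp-Mellit \cite{GHM}. In Section \ref{sec:comparison} we use asymptotics of differential equations to show that the braid variety has the homotopy type of a compactified Jacobian. Such a relation was predicted in \cite{STZ,Tri2}; homogeneous cases were studied in \cite{BBAMY}.

A homotopy equivalence sees only one grading, and the main task is to recover the other two. The idea is that on both sides they are determined by the multiplication by one class in $H^2$. For compactified Jacobians the required property was conjectured by Maulik-Yun \cite{MY} and established by Yuan \cite{Yuan} and Maulik-Shen-Yin \cite{MSY2} using the Fourier transform. In Section \ref{sec:higher} we use the same tool to prove it for nested Jacobians, which account for the higher $a$-degrees. In Section \ref{sec:recursion} we pass from a projective curve to the germ by a recursion that cuts one loop at a time. It uses operators due to Rennemo \cite{Ren} and Kivinen \cite{Kiv1}. Section \ref{sec:examples} contains examples.

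For $n=1$ the theorem is immediate, so we assume $n\ge2$.

\section{Braid varieties}\label{sec:braid}

\subsection{Conventions}
Coefficients are complex. We use mixed Hodge modules \cite{Sai} freely. A mixed Hodge structure with only types $(i,i)$ is called Hodge-Tate. It is graded by $H_{(i)}=F^i\cap W_{2i}$, functorially and compatibly with products. We call $i$ the \emph{Hodge degree}, and grade homology dually.

\begin{definition}
A finite dimensional graded space $V$ with an operator $e$ of degree $2$ is \emph{Lefschetz with center $\kappa$} if $e^k:V_{\kappa-k}\to V_{\kappa+k}$ is bijective for all $k\ge0$.
\end{definition}

This property passes to summands and through long exact sequences. The filtration $V_{\ge i}$ is the monodromy filtration of $e$, so it depends only on $e$ and $\kappa$.

Let $G=GL_n\supset B=TU$, $W=S_n$, $N_0=\binom n2$ and $\wedge^m=\wedge^m\C^n$. We identify the nilpotent cone $\cN$ with the unipotent variety by $u=e^{2\pi\ii\nu}$. Suppose that a space $Z$ carries a rank $n$ bundle with an endomorphism $\nu$. Let $Z_m\to Z$ parametrize the codimension $m$ subspaces containing the image of $\nu$, and let $\widetilde Z\to Z$ parametrize the invariant complete flags.

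The map $\widetilde\fg\to\fg\times_{\ft/W}\ft$ is a small resolution, so the direct image of the constant sheaf is $W$-equivariant. The same holds for the group. This defines the Springer action, for which $H^*(\widetilde Z)^W=H^*(Z)$. For nilpotent $\nu$ one has \cite{BM}
\begin{equation}\label{eq:springer}
H^k(Z_m)=\Hom_W\big(\wedge^m,H^{k+2s}(\widetilde Z)\big)(s),\qquad s=\tbinom m2 .
\end{equation}
For the pullback $Z_P$ of $T^*(G/P)\to\cN$ the same holds with $\mathrm{Ind}_{W_P}^W\mathrm{sgn}$ and $s=\dim P/B$. These are isomorphisms of sheaves on $[\cN/G]$, so they apply to all the variants of cohomology below. For a group $K$ acting on $Z$ we put $H^*_{K,c}(Z)=H^*(BK,R\pi_!\C)$, where $\pi:[Z/K]\to BK$.

\subsection{Relation to Khovanov-Rozansky homology}

\begin{definition}[\cite{Kho}]\label{def:HHH}
Let $R=\C[x_1,\dots,x_n]$ with $\deg x_j=1$. For $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ let $F_\beta$ be the tensor product of the complexes $[R\otimes_{R^{s_{i_k}}}R\to R]$, each in homological degrees $0,1$. For a bimodule $M$ let $\HH^\bullet(M)$ be the cohomology of $M\otimes\wedge^\bullet$ with differential $\sum(x_j-x_j')e_j\wedge$, where $M_l\otimes\wedge^m$ has degree $l$. Then $\HHH^{m,h,l}(\beta)=H^h(\HH^m(F_\beta))_l$.
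\end{definition}

Let $Z$ be the variety of tuples $(u,F_0,\dots,F_\ell)$, where $u$ is unipotent, the flags $F_{k-1},F_k$ are in relative position $s_{i_k}$, and $F_\ell=uF_0$. The next statement is a version of a theorem of Trinh \cite{Tri1}. We include a proof because the choice of supports matters for links.

\begin{proposition}\label{prop:HHH}
$\HHH^{m,h,l}(\beta)\cong\Hom_W\big(\wedge^m,H_{G,c}^{2l+2N_0+h}(\widetilde Z)_{(l+N_0)}\big)$.
\end{proposition}

\begin{proof}
For a word $\mathbf i$, define $Y_{\mathbf i}$ like $Z$, but allow any $u\in G$ and allow consecutive flags to coincide. We compute $H^*_{G,c}(Y_{\mathbf i})$ in two ways. Call $k-2i$ the \emph{excess} of $H^k_{(i)}$. A nonzero differential must raise the excess by one.

With $F_0$ fixed, $Y_{\mathbf i}$ becomes a $B$-torsor over the Bott-Samelson variety, whose $T$-equivariant cohomology is the Bott-Samelson bimodule $M_{\mathbf i}$. The equivariant Chern classes of the torsor are $x_j-x_j'$. The part of $H_c^*(B)$ of excess $m$ is $\wedge^m$, in Hodge degree $N_0+n-m$. So the Leray spectral sequence starts from the Koszul complex and has no later differentials. The part of $H^*_{G,c}(Y_{\mathbf i})$ of excess $m$ is therefore $\HH^m(M_{\mathbf i})$.

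Next consider the eigenvalue map $\widetilde Y_{\mathbf i}\to T$, with fiber $\widetilde Z_{\mathbf i}$ over $1$. Fix the invariant flag and stratify by the positions of all $F_k$ relative to it. Choosing $F_0,\dots,F_\ell$ and then $u$ shows that each stratum is an iterated affine bundle over $T$. Thus the equivariant direct images with compact support vanish in odd degrees, and in degree $2a$ they are extensions of constant variations of type $(a,a)$. By semisimplicity they are constant. The $W$-equivariant Leray spectral sequence starts from $H_c^*(T)\otimes H^*_{G,c}(\widetilde Z_{\mathbf i})$, and it degenerates because its differentials lower the excess. The part of $H^*_c(T)$ of excess $m$ is $\wedge^m$, in Hodge degree $n-m$. Taking invariants gives
$$
\HH^m(M_{\mathbf i})_l=\Hom_W\big(\wedge^m,H_{G,c}^{2l+2N_0}(\widetilde Z_{\mathbf i})\big),
$$
compatibly with restriction to subwords.

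Finally, the extension by zero of $\C_{\widetilde Z}$ is resolved by the constant sheaves on the $\widetilde Z_{\mathbf i}$, where $\mathbf i$ runs over the subwords of $\beta$. These have pure cohomology, so the resulting spectral sequence degenerates at $E_2$.
\end{proof}

\subsection{The Lefschetz property}
In Section \ref{sec:sectors} we choose $\beta$ to be divisible by the half twist. Let $w$ be its permutation. Let $T_1\cong(\C^*)^c$ be a coordinate subtorus with one coordinate from each cycle of $w$. Let $b_i(z)$ be the matrix with the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in rows $i,i+1$.

\begin{definition}
$\cM=\{(z,b)\in\C^\ell\times UT_1:\ u=b_{i_1}(z_1)\cdots b_{i_\ell}(z_\ell)\,b\text{ is unipotent}\}$.
\end{definition}

Allowing all $b\in B$ gives the locus in $Z$ where $F_0$ is standard. Conjugation by $\chi\in T$ multiplies the diagonal part $t$ of $b$ by $w^{-1}(\chi)\chi^{-1}$, so this locus is $T\times^{T^w}\cM$. Hence, preserving Hodge degrees,
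\begin{equation}\label{eq:slice}
H^k_{G,c}(\widetilde Z)=H^{k-n+c}_{T^w,c}(\wM).
\end{equation}
The product map $\C^\ell\times B\to G$ is smooth, since it is unchanged by braid moves and $Bw_0B$ is open. So all $\cM_P$ are smooth, and $\dim\wM=2\delta+N_0$.

Let $\TT=(\C^*)^{2\tilde g}$, where $\tilde g$ will be specified later, and let $\cM'=\cM\times\TT$. Let $\mathsf L\subset H^1(\cM')$ be spanned by $d\log$ of the entries of $t$ and of the coordinates on $\TT$.

\begin{proposition}\label{prop:lefschetz}
The cohomology of $\wM$ is Hodge-Tate, and $\dim\mathsf L=c-1+2\tilde g$. There is a class $\omega\in H^2(\cM)_{(2)}$ with the following properties.
\begin{enumerate}
\item[(a)] Its contraction with $\chi\in\ft^w$ is $-2\tr(\chi\,d\log t)$.
\item[(b)] The space $\C\omega\oplus\wedge^2\mathsf L$ embeds in $H^2(\cM')$.
\item[(c)] If $a\ne0$ and $\xi\in\wedge^2\mathsf L$ is nondegenerate on $\TT$, then $H^*(\wM')$, graded by Hodge degree, is Lefschetz for $a\omega+\xi$ with center $\delta+\tilde g$.
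\end{enumerate}
\end{proposition}

\begin{proof}
As in \cite{Mel}, put $(g_1|g_2)=\tr(g_1^{-1}dg_1\wedge dg_2\,g_2^{-1})$ and $(g_1|\cdots|g_r)=\sum_k(g_1\cdots g_{k-1}|g_k)$. Merging adjacent factors $g_k,g_{k+1}$ subtracts $(g_k|g_{k+1})$. This term vanishes for a pair from $B$ and $U$, for a monomial and a unitriangular matrix, and for two matrices depending on one variable.

Write the invariant flag as $g^{-1}B$, so that $u'=gug^{-1}\in U$, and set
$$
\omega_0=(g|b_{i_1}(z_1)|\cdots|b_{i_\ell}(z_\ell)|b)-(u'|g).
$$
By the merging rule, $\omega_0$ is unchanged when $g$ is multiplied on the left by a map to $B$. So it is a form on $\wM$. It is closed: $d(g_1|\cdots|g_r)$ is proportional to the bi-invariant $3$-form of the product minus those of the factors, and this $3$-form vanishes on $B$ and on curves.

\emph{Strata.} Stratify $\wM$ by the Bruhat cells $v_k$ of $gb_{i_1}(z_1)\cdots b_{i_k}(z_k)$. Necessarily $v_\ell=v_0=:v$. Take $g\in\dot vU$, and bring the partial products one by one to the form $Un_kU$ with $n_k$ monomial. Moving the right unipotent factor through $b_{i_k}(z_k)$ shifts $z_k$ to a new coordinate $\zeta_k$. If $v_{k-1}s_{i_k}>v_{k-1}$, then $v_k$ goes up and $\zeta_k$ is arbitrary. Otherwise either $\zeta_k=0$ and $v_k$ goes down, or $\zeta_k\neq0$ and $v_k=v_{k-1}$. In the last case we use
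$$
\begin{pmatrix}\zeta&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\\zeta^{-1}&1\end{pmatrix}\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix}\begin{pmatrix}1&-\zeta^{-1}\\0&1\end{pmatrix}.
$$
Renumber the stationary steps $1,\dots,r$, and let $\alpha_j$ be the image under the current $v_k$ of the simple root at step $j$. There are $(\ell-r)/2$ up steps.

The closing condition is $n_\ell t=\dot v$, and it leaves $N_0-\ell(v)$ free parameters in $b$. So the stratum is an iterated affine bundle of rank $N_0+(\ell-r)/2$ over a coset of a subgroup of $(\C^*)^r$ with Lie algebra
$$
\mathfrak s=\{\phi\in\C^r:\ \textstyle\sum\phi_j\alpha_j\in\mathfrak a\},\qquad \mathfrak a=v\ft_1 .
$$
Only merging monomial matrices contributes to $\omega_0$, and $(n_\ell|t)=0$. Therefore, on the stratum,
$$
\omega_0=\sum_{j<k}(\alpha_j,\alpha_k)\,d\log\zeta_j\wedge d\log\zeta_k .
$$
By induction on the steps, $\pi:=s_{\alpha_r}\cdots s_{\alpha_1}=vw^{-1}v^{-1}$. Thus $\mathfrak a$ is complementary to the image of $\pi-1$, which lies in the span of the $\alpha_j$. Hence $\dim\mathfrak s=r-n+c$.

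\emph{Nondegeneracy.} Suppose that $\omega_0(\phi,\cdot)=0$ on $\mathfrak s$. On $\C^r$ this functional has the form $\phi'\mapsto(\sum\phi'_j\alpha_j,\psi)$ with $\psi\in\mathfrak a^\perp$. Put $p_k=p_0+\sum_{j\le k}\phi_j\alpha_j$, with $p_0$ chosen so that $p_0+p_r=-\psi$. Then $(\alpha_k,p_{k-1}+p_k)=0$, that is, $p_k=s_{\alpha_k}p_{k-1}$. So $(\pi-1)p_0\in\mathfrak a$, which forces $\pi p_0=p_0$. Now $p_0\in\mathfrak a^\perp$ is $\pi$-invariant, so $p_0=0$ and $\phi=0$.

The vector field of $\chi\in\ft^w$ is $-\phi$, where $\phi$ is defined by $p_0=v\chi$ and $p_k=s_{\alpha_k}p_{k-1}$. The same calculation gives (a) for $\omega_0$ on each stratum, hence on $\wM$.

\emph{Conclusion.} The stratification and Poincar\'e duality show that $H^*(\wM)$ is Hodge-Tate. Let $\omega$ be the component of $[\omega_0]$ of Hodge degree $2$. It has the same restrictions to the strata and satisfies (a). It is $W$-invariant, because the non-invariant part of $H^2(\wM)$ is detected on Springer fibers and so has Hodge degree $1$.

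On the stratum where all $v_k=w_0$, the matrix $t$ ranges over $T_1\cap SL_n$, and $\omega$ has rank $2\delta>c-1$. This gives $\dim\mathsf L$ and (b).

For (c), let $(\phi,\phi')$ lie in the radical of $a\omega+\xi$ on $\mathfrak s\oplus\mathrm{Lie}\,\TT$. Pairing with the vector fields $\chi$, which are killed by $\mathsf L$, gives $d\log t(\phi)=0$. Pairing with $\mathrm{Lie}\,\TT$ then gives $\phi'=0$, and so $\phi=0$. Hence $H_c^*$ of each stratum of $\wM'$ is Lefschetz with center
$$
N_0+\tfrac12(\ell-r)+\tfrac12(r-n+c)+\tilde g=N_0+\delta+\tilde g .
$$
The same follows for $H_c^*(\wM')$, and duality gives (c).
\end{proof}

\subsection{Symmetry}
Let $T_0=T^w/\C^*$. Choose a rational basis $\theta_1,\dots,\theta_{c-1}$ for the span of the entries of $d\log t$. Let $\cL$ be the local system on $\cM$ with fiber $\C[[\lambda_1,\dots,\lambda_{c-1}]]$ and monodromy $\exp(\sum\lambda_j\theta_j)$. It is an inverse limit of admissible Hodge-Tate variations. Homology with coefficients in $\cL$ is the product of its Hodge graded pieces, and $\lambda_j$ raises the degree by one.

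\begin{proposition}\label{prop:symmetry}
As $W$-modules, $H_k(\wM,\cL)_{(i)}\cong H_{T_0,c}^{2N_0+2\delta+2i-k}(\wM)_{(N_0+i)}$.
\end{proposition}

\begin{proof}
The modules $\mathrm{Ind}_{W_P}^W\mathrm{sgn}$ span the representation ring. So it suffices to compare dimensions for each smooth variety $Y=\cM_P$. Put $s=\dim P/B$. Then $\dim Y=2\delta+N_0-2s$, and $H_c^*(Y)$ is Lefschetz for $\omega$ with center $\kappa=N_0+\delta-s$.

Take a $T_0$-equivariant smooth compactification of $Y$ with normal crossing boundary $D$. Represent $\omega\in F^2H^2$ by its logarithmic $2$-form. By Proposition \ref{prop:lefschetz}(a), there is a basis of $\ft_0$ whose contractions satisfy $\iota_j\omega=\theta_j$ and $\iota_j\theta_k=0$. Let $\mathsf A^{p,q}$ be the Dolbeault complex of $\Omega^p(\log D)(-D)$, and consider
$$
\mathsf M=\mathsf A\otimes\C[\mu_1,\dots,\mu_{c-1},\lambda_1,\dots,\lambda_{c-1}],\qquad
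d=\bar\partial+\sum\mu_j\iota_j+\sum\lambda_j\theta_j .
$$
Give it the Hodge degree $p+\deg_\mu-\deg_\lambda$ and the level $q+\deg_\mu+\deg_\lambda$. The differential preserves the first and raises the second by one. The quotient $\mathsf M/(\lambda)$ is the Hodge graded Cartan complex, and $\mathsf M/(\mu)$ is the Hodge graded de Rham complex of $\cL$. The Hodge spectral sequences degenerate \cite{Sai,Tel}. So these quotients compute $H^*_{T_0,c}(Y)$ and $H_c^*(Y,\cL)$, with cohomological degree equal to Hodge degree plus level.

The operator $\mathsf e=\omega+\sum\mu_j\,\partial/\partial\lambda_j$ commutes with $d$. Together with $\mathsf h=(\text{Hodge degree})-\kappa$, it makes $\mathsf M$ a complex of rational modules over a Borel subgroup of $SL_2$. Let $\mathsf M'$ be its derived induction to $SL_2$. This is an $SL_2$-equivariant dg module over $\C[\mu,\lambda]$, where each pair $\mu_j,\lambda_j$ spans a standard representation.

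We claim that the evaluation map $\mathsf M'\to\mathsf M$ is a quasi-isomorphism. The filtration by polynomial degree is finite in each level. Its graded pieces have cohomology $H^*_c(Y)\otimes\C[\mu,\lambda]_j$, which extends to an $SL_2$-module by the Lefschetz property. Derived induction returns such a module unchanged, since $H^*(\PP^1,\cO)=\C$. This proves the claim.

The Weyl element acts on $\mathsf M'$ and exchanges the ideals $(\mu)$ and $(\lambda)$. So $\mathsf M/(\mu)$ and $\mathsf M/(\lambda)$ have isomorphic cohomology, with level preserved and $\mathsf h$ reversed. By Poincar\'e duality, $H_k(Y,\cL)_{(i)}$ has level $\dim Y-k+i$ and Hodge degree $\dim Y-i$ in $H_c^*(Y,\cL)$. It therefore matches $H^{2\kappa+2i-k}_{T_0,c}(Y)_{(N_0+i)}$. After the shifts by $s$, this is the assertion.
\end{proof}

\section{Comparison with affine Springer fibers}\label{sec:comparison}

Choose coordinates in which $f$ is a Weierstrass polynomial of degree $n$ in $y$. The affine Springer fiber $\Sp$ is the space of fractional ideals $M$ of $\cO_C$. It carries the rank $n$ bundle $M/xM$ with the nilpotent endomorphism $y$. Uniformizers of the branches generate a group $\Lambda\cong\Z^c$, which acts freely with compact quotient \cite{KL}. We will use that a continuous deformation of a free proper action of $\Lambda$ does not change the homotopy type of the quotient.

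\begin{theorem}\label{thm:comparison}
There are homotopy equivalences $\Sp_m/\Lambda\simeq\cM_m$ which commute up to homotopy with the projections to $m=0$.
\end{theorem}

We attach to a matrix $A(x)$ with characteristic polynomial $f$ the approximate Stokes matrices of the equation $x\,d\Xi/dx=\tau A\Xi$, for large $\tau$.

\subsection{Sectors}\label{sec:sectors}
Put $x=e^\zeta$ and $\vartheta=\operatorname{Im}\zeta$. A prime denotes $d/d\zeta$. Let $\gamma=\diag(\gamma_1,\dots,\gamma_n)$ list the roots of $f$, and let $Q=\int_{-\infty}^\zeta\gamma\,d\zeta$. Then $\gamma(\zeta+2\pi\ii)=w^{-1}\gamma(\zeta)w$ for a permutation matrix $w$. Also $\gamma,Q=O(x)$, and $\gamma_i-\gamma_j\sim c_{ij}x^{d_{ij}}$ with $d_{ij}\ge1$.

Choose generic, closely spaced angles $\vartheta_k$ with $\vartheta_{k+L}=\vartheta_k+2\pi$. Let $\Sigma_k$ be the strip $\vartheta_{k-1}-\eta<\vartheta<\vartheta_k+\eta$. For small $\eta$ and $r_0$, the following hold for $|x|\le r_0$ and all $i\ne j$.
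\begin{enumerate}
\item[(S1)] $\re(\gamma_i-\gamma_j)\ne0$ on the closure of $\Sigma_k\cap\Sigma_{k+1}$.
\item[(S2)] There is a direction $v_k$ within $45^\circ$ of the vertical, independent of $i,j$, such that $\re\big(v_k(\gamma_i-\gamma_j)\big)\ne0$ on the closure of $\Sigma_k$.
\end{enumerate}
Indeed, the arguments of all $\gamma_i-\gamma_j$ are almost constant on a thin strip. Call the matrix entry $(i,j)$ \emph{forbidden at $k$} if $\re Q_i>\re Q_j$ on $\Sigma_k\cap\Sigma_{k+1}$. The matrices whose forbidden entries vanish form a Borel subgroup $B_k$.

The $Q_i$ trace the same braid as the $\gamma_i$, as one sees by linear interpolation. The argument of $Q_i-Q_j$ increases with $\vartheta$. So this braid is the product of the positive lifts of the relative positions of $B_{k-1},B_k$, and we take this word for $\beta$. The $Q_i/x$ also trace a positive braid, so $\beta$ is divisible by the full twist.

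\subsection{Two framed spaces}
Fix $m$. Let $\mathcal W$ be the space of tuples $(S_0,\dots,S_{L-1},V)$ such that $S_k\in G$, the matrix $u=w(S_0\cdots S_{L-1})^{-1}$ is unipotent, and $V\supset\operatorname{im}(u-1)$ has codimension $m$. Let $\cS\subset\mathcal W$ be defined by $S_k\in B_k$. We put $S_{k+L}=w^{-1}S_kw$, $C_0=1$ and $C_{k+1}=C_kS_k$.

Let $\cO_r$ be the Fr\'echet space of smooth functions on $|x|\le r$ that are holomorphic inside. Fix points $x_k\in\Sigma_k$, $0\le k<L$, much closer to $0$ than all radii $r$ used below. Let $\cE_r$ be the space of tuples $(A,R_0,\dots,R_{L-1},V)$ such that $A\in\mathfrak{gl}_n(\cO_r)$, $A(0)$ is nilpotent, $R_k\in G$, $R_0=1$, and $V\supset\operatorname{im}A(0)$ has codimension $m$. Let $\cD_r\subset\cE_r$ be defined by
\begin{equation}\label{eq:higgs}
\det(y-A)=f,\qquad A(x_k)R_k=R_k\gamma(x_k).
\end{equation}

Mark one point over $x_0$ on each branch. Let $T'\subset T^L$ consist of the tuples $(t_k)$ for which the marked entries of $t_0$ are $1$, and put $t_{k+L}=w^{-1}t_kw$. This torus acts by $S_k\mapsto t_k^{-1}S_kt_{k+1}$, $A\mapsto t_0^{-1}At_0$, $R_k\mapsto t_0^{-1}R_kt_k$ and $V\mapsto t_0^{-1}V$.

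\begin{lemma}\label{lem:framed}
Compatibly with $T'$, one has $\cS\simeq\cM_m\times T'$ and $\cD_r\simeq(\Sp_m/\Lambda)\times T'$. The space $\cD_r$ is an absolute neighborhood retract (ANR), and decreasing $r$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The flags $F_k$ fixed by $C_kB_kC_k^{-1}$ form a chain of type $\beta$ with $F_L=u^{-1}F_0$. Thus $\cS$ parametrizes such chains, with a basis $C_k$ adapted to each pair $F_{k-1},F_k$, modulo $G$. Both $\cS/T'$ and $\cM_m$ are torsors under unipotent groups over the stack of chains in which the $c$ marked graded lines of $F_0$ are trivialized. The diagonal entries of the $S_k$ trivialize the torsor $\cS\to\cS/T'$.

A fractional ideal defines a sheaf on the curve, equal to $\cO$ away from $0$. Its direct image is a rank $n$ bundle on the disc, with the endomorphism $y$ and with canonical eigenframes at the $x_k$. Let $\widetilde\cD$ parametrize a point of $\Sp_m$, a rescaling of these frames by $T'$, and a trivialization of the bundle that extends the frame at $x_0$. This is a principal bundle over $\Sp_m\times T'$, since the affine Grassmannian has local sections to $GL_n(\C[x^{\pm1}])$. The structure group is $\{g\in GL_n(\cO_r):g(x_0)=1\}$, which is homeomorphic to a Fr\'echet space by the logarithmic derivative.

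The matrix of $y$ gives a map $\widetilde\cD\to\cD_r$. Its fibers are the free orbits of the group of meromorphic functions on the normalization that are invertible away from $0$ and equal $1$ at the marked points. This group is the product of $\Lambda$, suitably normalized, and a vector space.

We construct local sections. On a branch with coordinate $z$, put $\phi_A=\xi\operatorname{adj}(y-A)$, where the covector $\xi$ is chosen so that $\phi_A$ has no zeros on the boundary. For $z\ne0$ this is a section of the left eigenline. Let $q_A=\prod(1-a/z)$, taken over its zeros $a$. The nonzero zeros move continuously with $A$, and boundedly many can emerge from $0$, so $q_A$ is continuous in $A$. After scaling by constants, the covectors $\phi_A/q_A$ identify $(\cO_r^n,A)$ with a fractional ideal. Its index is a winding number, hence locally constant, so the ideal varies continuously.

It follows that $\cD_r$ is locally a retract of an ANR, and that $\cD_r\simeq(\Sp_m\times T')/\Lambda$. Here $\Lambda$ acts on $T'$ by translations, which we deform to the identity.
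\end{proof}

\subsection{Asymptotic families}
A \emph{family} is a sequence of continuous maps from a finite complex $\Omega$, indexed by the large integers $\tau$. All estimates are uniform on $\Omega$. A homotopy is a family over $\Omega\times[0,1]$. A family of matrices is \emph{moderate} if it and its inverse have norm at most $e^{o(\tau)}$.

\begin{definition}
A \emph{Higgs family of radius $r$} is a relatively compact family in $\cE_r$ that satisfies \eqref{eq:higgs} up to $o(1)$. A \emph{Stokes family of rate $\sigma>0$} is a family in $\mathcal W$ in which the $S_k$ are moderate and their forbidden entries have size at most $e^{-\sigma\tau}$.
\end{definition}

\begin{lemma}\label{lem:classes}
For each radius, homotopy classes of Higgs families correspond bijectively to sequences of classes in $[\Omega,\cD_r]$, up to finitely many terms. For each rate, the same holds for Stokes families and $[\Omega,\cS]$.
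\end{lemma}

\begin{proof}
A Higgs family accumulates only on $\cD_r$, so a neighborhood retraction onto $\cD_r$ moves it by $o(1)$. Since $\cE_r$ is an ANR, families at distance $o(1)$ are homotopic. Since $\cD_r$ has the homotopy type of a finite complex, maps and homotopies into it can be kept in a compact set.

Let $\mathcal W(a,\epsilon)$ be the compact set where $\|S_k^{\pm1}\|\le a$ and the forbidden entries have size at most $\epsilon$. Hardt's theorem \cite[Theorem 9.3.2]{BCR} says that a continuous semialgebraic map is trivial over each piece of some finite semialgebraic partition of its target. Apply it to the parameters $(a,\epsilon)$. One piece contains a region $a\ge a_0$, $0<\epsilon\le a^{-K}$. So in this region the inclusions $\cS\supset\mathcal W(a,0)\subset\mathcal W(a,\epsilon)$ are homotopy equivalences. Take $a=e^{o(\tau)}$ and $\epsilon=e^{-\sigma\tau}$.
\end{proof}

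\begin{definition}
\emph{Good frames} for a Higgs family of radius $r$ are families of fundamental solutions $\Xi_k$ of $\Xi'=\tau A\Xi$, with $\Xi_{k+L}(\zeta+2\pi\ii)=\Xi_k(\zeta)w$, such that $g_k=\Xi_ke^{-\tau Q}$ satisfies:
\begin{enumerate}
\item[(G1)] $g_k$ is moderate on compact subsets of $\Sigma_k\cap\{|x|\le r\}$;
\item[(G2)] $g_k(x_k)=(R_k+o(1))t_k$ with $t_k$ positive diagonal.
\end{enumerate}
\end{definition}

Since $A(0)$ is nilpotent, $\Xi_0=H(x)x^\nu$ with $H$ holomorphic and invertible and $\nu$ nilpotent. Good frames \emph{yield} the family $S_k=\Xi_k^{-1}\Xi_{k+1}$ in $\mathcal W$, with $u=e^{2\pi\ii\nu}$ and subspace $H(0)^{-1}V$. On $\Sigma_k\cap\Sigma_{k+1}$ we have
\begin{equation}\label{eq:overlap}
e^{\tau Q}S_ke^{-\tau Q}=g_k^{-1}g_{k+1}.
\end{equation}
Since $Q\to0$ as $x\to0$, the $S_k$ are moderate. Evaluating at $|x|=r/2$ bounds the forbidden entries. So we get a Stokes family, whose rate depends only on $r$.

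\begin{lemma}\label{lem:direct}
A Higgs family of radius $r$ has good frames after restriction to radius $r/2$. Any two systems of good frames for a Higgs family are homotopic.
\end{lemma}

\begin{proof}
This is the classical WKB construction. Fix a small $\rho>0$. Take a parallelogram in the closure of $\Sigma_k$ and in $|x|<r$, with two sides on the edges of the strip and two sides parallel to $v_k$, that covers $\rho\le|x|\le r/2$. On it, for large $\tau$, write $A=R\tilde\gamma R^{-1}$ with $\tilde\gamma\to\gamma$ diagonal. Normalize $R$ by applying the spectral projections to the columns of $R_k$ at $x_k$, and by requiring that $E=R^{-1}R'$ have zero diagonal. Then $R^{\pm1}$ and $E$ are bounded. Let $\tilde Q=Q(x_k)+\int_{x_k}\tilde\gamma\,d\zeta$. The matrix $\Xi_k=R(1+Y)e^{\tau\tilde Q}$ is a solution if
$$
Y_{ij}(\zeta)=-\int_{\zeta_{ij}}^\zeta e^{\tau(\tilde Q_i-\tilde Q_j)(\zeta)-\tau(\tilde Q_i-\tilde Q_j)(\xi)}(E+EY)_{ij}(\xi)\,d\xi .
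$$

For $i\neq j$, (S1) and (S2) give a corner $\zeta_{ij}$ from which every point is reached with $\re(\tilde Q_i-\tilde Q_j)$ decreasing at a definite rate: go along a horizontal side and then along $\pm v_k$. These integral operators have norm $O(1/\tau)$. For $i=j$ take any corner. That operator is bounded and involves only off-diagonal entries of $Y$. So iteration converges, continuously in the parameters, to a holomorphic $Y=O(1/\tau)$. Letting $\rho\to0$ slowly enough with $\tau$ gives good frames.

Suppose that $\hat\Xi_k=\Xi_kD_k$ also satisfy (G1). Then $e^{\tau Q}D_ke^{-\tau Q}$ is moderate near $x_k$. Since $\re(Q_i-Q_j)$ has no local maximum, its off-diagonal entries at $x_k$ are exponentially small. Hence $\diag D_k$ is moderate, and
\begin{equation}\label{eq:columns}
\hat g_k(x_k)=(R_k+o(1))\,t_k\diag D_k .
\end{equation}
If the $\hat\Xi_k$ satisfy (G2) too, the diagonal entries of $D_k$ have argument $o(1)$. Then $\det(1-s+sD_k)$ is moderate for $0\le s\le1$, so $(1-s)\Xi_k+s\hat\Xi_k$ are good frames.
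\end{proof}

\begin{lemma}\label{lem:inverse}
Let $r\le r_0$.
\begin{enumerate}
\item[(a)] If all $|Q_i-Q_j|\le\sigma$ for $|x|\le r$, then every Stokes family of rate $\sigma$ is yielded by good frames for a Higgs family of radius $r/2$.
\item[(b)] Two Higgs families of radius $r$, with good frames yielding the same Stokes family, are homotopic at radius $r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the left side of \eqref{eq:overlap} is moderate on compact subsets of the overlaps. On the circle $|x|=r$ define Hermitian forms $h_0(\vartheta)=|e^{\tau Q}C_k^{-1}(\cdot)|^2$ for $\vartheta_{k-1}\le\vartheta<\vartheta_k$. Call a family of smooth forms $h(\vartheta)$ \emph{tame} if, for some constant $K$,
$$
h(\vartheta+2\pi)=u^*h(\vartheta)u,\qquad e^{-o(\tau)}h_0\le h\le e^{o(\tau)}h_0,\qquad \pm\,dh/d\vartheta\le K\tau h .
$$
These conditions are convex. The convolution of $h_0$ with $1/\cosh(K\tau\vartheta)$ is tame for large $K$. We now construct a Higgs family with good frames from any tame $h$, which proves (a).

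A smooth loop of positive matrices equals $H^*H$ for some $H\in GL_n(\cO_r)$. The factor $H$ is unique up to a constant unitary matrix and can be chosen continuously \cite[Theorem 8.1.1]{PS}. So $h=\Xi_0^*\Xi_0$ with $\Xi_0=Hx^\nu$. Put $\Xi_k=\Xi_0C_k$ and $A=\tau^{-1}\Xi_0'\Xi_0^{-1}$, and transport $V$ by $H(0)$.

\emph{The matrix $A$ is locally bounded.} For real $s$, the matrix $\Xi_0(\zeta+\ii s)\Xi_0(\zeta)^{-1}$ is a holomorphic function of $x$ on the disc. Its norm is at most $e^{K\tau|s|/2}$ on the boundary, hence everywhere. Differentiating at $s=0$ bounds $A-A^*$. Since $\tr A(0)^2=0$, this bounds $A(0)$. By the Borel-Carath\'eodory inequality, $A$ is bounded on smaller discs.

\emph{Condition (G1).} The functions $\psi_k=\tau^{-1}\log\|g_k^{-1}\|$ are subharmonic. They agree up to $o(1)$ on overlaps and are $o(1)$ on $|x|=r$. The maximum principle for $H^{-1}$ gives $\psi_k\le K_1+o(1)$ on each annulus $\rho\le|x|\le r$, with $K_1$ independent of $\rho$.

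Let $\lambda$ be the linear function of $\re\zeta$ that equals $K_1$ at $\log\rho$ and $0$ at $\log r$. Fix $\epsilon>0$. Let $\mu$ be the supremum of $\psi_k-\lambda+\epsilon(\re\zeta)^2$ on the annulus, over all $k$ and $\vartheta_{k-1}\le\vartheta\le\vartheta_k$. This function remains subharmonic after subtracting $\frac\epsilon2|\zeta-\zeta_0|^2$. Apply the maximum principle on the part of the annulus within $\eta/2$ of each $\zeta_0$. We get
$$
\mu\le\max(\mu-\epsilon\eta^2/8,\ \epsilon\log^2\rho)+o(1),
$$
so $\mu\le\epsilon\log^2\rho+o(1)$. Letting $\epsilon\to0$ and then $\rho\to0$ gives $\psi_k\le o(1)$ on compact sets. Also, $\log|\det g_k|$ extends harmonically to the disc and is $o(\tau)$ on its boundary. So $g_k$ is moderate.

\emph{The spectrum.} The $i$-th column $g$ of $g_k$ satisfies $g'=\tau(A-\gamma_i)g$. Suppose that $(A-\gamma_i)^{-1}$ is bounded on some fixed small disc, along a subsequence. By Cauchy's estimate, shrinking this disc by $K_2/\tau$ halves $\sup|g|$. Iterating shows that $g$ is exponentially small at the center, contradicting (G1). So each $\gamma_i$ is an eigenvalue of every limit of $A$, and $\det(y-A)\to f$.

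\emph{Condition (G2).} Let $R_k$ be $g_k(x_k)$ with its columns scaled to unit length. Compare our frames with those of Lemma \ref{lem:direct} for any pointwise choice of unit eigenvectors. By \eqref{eq:columns}, the $R_k$ are eigenframes up to $o(1)$ and have bounded inverses. The constant gauge transformation $R_0^{-1}$ completes the construction.

For (b), the two families give tame forms $\Xi_0^*\Xi_0$. Apply the construction to the segment joining them. By the uniqueness of $H$, the ends of this homotopy differ from the given families by $o(1)$ and by bounded positive rescalings of the $R_k$. Both differences can be removed by a homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Consider the Higgs families of radius $r_0/2$ with good frames. By Lemmas \ref{lem:direct} and \ref{lem:inverse}(a), they realize every class on either side of Lemma \ref{lem:classes}; note that a bounded family in $\cS$ has every rate.

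Suppose that two of them have the same Higgs class. Choose good frames along a homotopy, and connect the ends by Lemma \ref{lem:direct}. This shows that the Stokes classes agree. Conversely, suppose that the Stokes classes agree. Apply Lemma \ref{lem:inverse}(a) to a homotopy and Lemma \ref{lem:inverse}(b) to its ends. This shows that the Higgs classes agree. Only finitely many radii occur here, and they do not depend on the $x_k$.

We obtain a bijection between sequences in $[\Omega,\cD_r]$ and sequences in $[\Omega,\cS]$. It is natural for sequences of maps of parameter spaces. Take for $\Omega$ finite models of the two spaces. The identity classes give sequences of maps in both directions, and by naturality these are homotopy inverse for large $\tau$.

The bijection commutes with forgetting $V$, and with multiplication by maps from $\Omega$ to the compact form of $T'$. So in the decompositions of Lemma \ref{lem:framed}, the equivalence is homotopic to a map $(p,t)\mapsto(\phi(p),t\,\psi(p))$. Then $\phi$ is the required equivalence.
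\end{proof}

\section{Higher $a$-degrees}\label{sec:higher}

\subsection{A family of projective curves}
By finite determinacy and Bertini's theorem, we may take $f=y^n+\sum a_i(x)y^{n-i}$ with $\deg a_i\le iD$, for large $D$, so that the following holds. The curve $X$ that $f$ defines in the total space $S$ of $\cO_{\PP^1}(D)$ is integral, smooth away from $0$, and \'etale over $x=\infty$. Let $\tilde g$ be its geometric genus, and put $g=\delta+\tilde g$.

Let $\cB$ be a small \'etale neighborhood of $f$ in the space of such polynomials, and let $\cX\to\cB$ be the family of curves. Fix a section $\infty$ over $x=\infty$. Let $\cJ\to\cB$ be the compactified Jacobian, with central fiber $J$. Let $\mathcal F$ be the universal sheaf, trivialized along $\infty$, and let $E$ be its direct image on $\cJ\times\PP^1$. The theta class $\Theta=-c_1(R\Gamma(\mathcal F))$ is relatively ample.

Evaluation of $(E,y)$ at any point of $\PP^1$ is a smooth map $\cJ\to[\fg/G]$. Indeed, the obstruction group at a sheaf $M$ is dual to $\Hom(M,M(-D-1))=0$. We use the point $x=0$ to define $\cJ_m$ and $\cX^{[l]}_m$. The Abel-Jacobi map $\cX^{[l]}\to\cJ$ is a projective bundle for $l\ge2g-1$. So $\cX^{[l]}\to[\fg/G]$ is smooth for such $l$, and for all $l$ by adding general points. In particular $\cJ_m$ and $\cX^{[l]}_m$ are smooth. The part of $X^{[l]}_m$ supported at $0$ is $C^{[l]}_m$.

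By the product formula \cite{Lau}, $J$ is homeomorphic to a quotient $(\Sp\times\mathrm{Jac}(\widetilde X))/\Lambda$, where $\widetilde X$ is the normalization. The action of $\Lambda$ differs from its action on the first factor by a homomorphism to the connected group $\mathrm{Pic}^0X$. Deforming this homomorphism to the trivial one and using Theorem \ref{thm:comparison}, we get compatible equivalences
\begin{equation}\label{eq:product}
J_m\simeq(\Sp_m/\Lambda)\times\mathrm{Jac}(\widetilde X)\simeq\cM'_m .
\end{equation}

\subsection{The Macdonald formula}

\begin{lemma}\label{lem:det}
For $j:G\hookrightarrow\fg$, the complex $Rj_*\C$ has a filtration whose $m$-th piece is the direct image of $\C_{\fg_m}[-m^2]$, twisted to be pure of weight $m$. On $[\cN/G]$ it is the direct sum of these pieces.
\end{lemma}

\begin{proof}
Let $j':(\C^*)^n\hookrightarrow\ft$. The map $\widetilde\fg\to\ft$ is smooth. So $Rj_*\C$ is obtained by pulling $Rj'_*\C$ back to $\widetilde\fg$, pushing it to $\fg$ and taking $W$-invariants. The sheaf $R^mj'_*\C$ is induced from $\C_{\{t_1=\dots=t_m=0\}}(-m)$, on which $S_m\times S_{n-m}$ acts by $\mathrm{sgn}\boxtimes1$. The sign part of the Springer sheaf of $\mathfrak{gl}_m$ is $\C_0[-m(m-1)](-\binom m2)$. This identifies the pieces. Over $\cN$ only the stalk of $Rj'_*\C$ at $0$ matters. It is a complex of $W$-modules, so it splits.
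\end{proof}

Let $\cZ$ be $\cJ$ or $\cX^{[l]}$. Let $K^m(\cZ)$ be the direct image of $\C_{\cZ_m}[-m^2]$ on $\cB$, twisted as in the lemma. A perverse sheaf shifted by $[-i-\dim\cB]$ is said to have perverse degree $i$. For a direct sum $K$ of such complexes, let $P_\bullet$ be the perverse filtration on the stalk $K_f$, and put
$$
p(K;s)=\sum s^i\dim\gr_i^PK_f .
$$

Now let $j$ be the inclusion into $\cB$ of the locus of curves that avoid $0$, and put $\cK(\cZ)=Rj_*j^*K^0(\cZ)$. This locus is given by $\det y\ne0$. By Lemma \ref{lem:det} and base change, $\cK(\cZ)$ is filtered with pieces $K^m(\cZ)$, and
\begin{equation}\label{eq:split}
\cK(\cZ)_f\cong\bigoplus_mK^m(\cZ)_f
\end{equation}
as modules over the cohomology of the central fiber of $\cZ$.

\begin{proposition}\label{prop:macdonald}
One has $p(\cK(\cZ);s)=\sum_mp(K^m(\cZ);s)$, and
$$
\sum_lq^l\,p\big(K^m(\cX^{[l]});s\big)=\frac{p(K^m(\cJ);qs)}{(1-q)(1-qs^2)} .
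$$
\end{proposition}

\begin{proof}
The functor $Rj_*j^*$ is perverse exact, since $j$ is affine. By the decomposition theorem for $K^0$, we get $\cK=\bigoplus\cK^i$ with $\cK^i$ of perverse degree $i$. The weight spectral sequence shows that $\gr^W_m\cK^i$ is a subquotient of the part of $K^m$ of perverse degree $i$. By semisimplicity it is a summand. Hence
$$
\dim\cK_f\le\sum_{i,m}\dim(\gr_m^W\cK^i)_f\le\sum_m\dim K^m_f .
$$
By \eqref{eq:split} these are equalities. This proves the first claim. It also shows that $p(K^m;s)$ is computed by applying $\gr_m^WRj_*j^*$ to each simple summand of $K^0$.

Since all total spaces are smooth, \cite{MY,MS} give $K^0(\cJ)=\bigoplus_iI_i$, where $I_i$ is the intermediate extension of $\wedge^iH^1$ of the smooth fibers, placed in perverse degree $i$. They also give $K^0(\cX^{[l]})=\bigoplus_{k\ge0,\ i+k\le l}I_i[-2k](-k)$. The formula follows.
\end{proof}

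\subsection{The theta class}
The map $\fg_m\to\fg$ is small onto its image, and $\dim\fg_m=n^2-m^2$. So the relative hard Lefschetz theorem applies to $\Theta$. It shows that $\gr^PH^*(J_m)$ is Lefschetz with center $g$.

\begin{lemma}\label{lem:fourier}
Over a small ball around $f$, there is an element $\mathsf T$ of degree $-2$ in the algebra $\mathrm{Ext}^*(K^0(\cJ),K^0(\cJ))$ that is conjugate to $-\Theta$ plus terms of higher degree.
\end{lemma}

\begin{proof}
Let $\cH=\PP(\mathcal F)$ parametrize the colength one inclusions $M'\subset M$, and let $q$ be the support of $M/M'$. The evaluation maps are smooth, so $\cH$ is smooth of dimension $\dim\cJ+1$, and the locus $\dim M|_q\ge2$ has codimension $2$. Away from it, $\cH$ is open in $\cJ\times_\cB\cX$. So the locus where $q$ is a singular point of its curve has codimension at least $2$. The map
$$
\cH\to\cJ\times_\cB\cX\times_\cB\cJ,\qquad (M'\subset M)\mapsto(M,q,M'(\infty)),
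$$
is finite, since the ratio of two inclusions in one fiber has finitely many possible divisors.

Arinkin's Poincar\'e sheaf $\mathcal P$ on $\cJ\times_\cB\cJ$ and its dual are flat over both factors with Cohen-Macaulay fibers, and $\mathcal P$ defines a derived equivalence \cite{Ari}. Conjugate tensoring with $\mathcal F$ by this equivalence. Up to a line bundle from $\cB$, the resulting kernel on $\cJ\times_\cB\cX\times_\cB\cJ$ is
$$
\mathcal Q=R\pi_*(\mathcal P^\vee\otimes\mathcal F\otimes\mathcal P)[g],
$$
where $\pi$ forgets the common factor $\cJ$. For smooth $q$ we are conjugating a line bundle, and $\mathcal Q$ is the graph of a translation. Replacing $\mathcal P$ by its dual if necessary, $\mathcal Q$ equals $\cO_\cH$ there.

For fixed $(M,q)$ on a curve with delta invariant $\delta'$, the fiber of the support of $\mathcal Q$ has dimension at most $\delta'$, and such curves have codimension at least $\delta'$ in $\cB$ \cite[proof of Proposition 3.2]{MSY1}. So the part of the support with singular $q$ has dimension at most $\dim\cJ$, and the whole support has codimension $g$. The sheaf being pushed forward is maximal Cohen-Macaulay. Thus $\mathcal Q$ lies in degrees $\le0$ and its dual lies in degrees $\le g$. These bounds imply that $\mathcal Q$ is a Cohen-Macaulay sheaf of codimension $g$ \cite[Lemma 7.7]{Ari}. Its support is therefore the image of $\cH$. It agrees with the direct image of $\cO_\cH$ outside codimension $2$, hence everywhere.

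Riemann-Roch gives a ring homomorphism from the $K$-theory of kernels to $H_*^{BM}(\cJ\times_\cB\cJ)$, which is our Ext algebra \cite[Theorems 5.11.11, 8.6.7]{CG}. Push forward along $\cX$. We find that $\mathrm{ch}\,R\Gamma(\mathcal F)$ is conjugate to $\mathrm{td}(T_{\cH/\cJ})\cap[\cH]$.

Put $E_1=E^\vee\otimes\cO_{\PP(E)}(1)$. In the bundle $\PP(E)$ over $\cJ\times S$, the variety $\cH$ is the zero locus of a regular section of $E_1\otimes\cO_{\PP^1}(D)$. So
$$
T_{\cH/\cJ}=T_S-1+E_1\cdot(1-\cO_{\PP^1}(D)).
$$
Hence $\mathrm{td}-1$ is the class of the divisor $x=\infty$ times a polynomial in the Chern classes of $E_1$. This divisor consists of $n$ graphs of translations, each homotopic to the identity over the ball. On it $E_1$ is topologically trivial, since the fibers of $\mathcal F$ at all smooth points are topologically isomorphic. So our class is $\mathsf T=[\cH]$ plus a scalar. Now compare nilpotent parts.
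\end{proof}

\begin{theorem}\label{thm:splitting}
The filtration $P$ on $H^*(J_m)$ is split by a grading that is Lefschetz for $\Theta$ with center $g$.
\end{theorem}

\begin{proof}
The Ext algebra acts on $V=\cK(\cJ)_f$ by functoriality, and $\mathsf TP_i\subset P_{i-2}$. Rescaling by cohomological degree shows that $\Theta$ is a limit of multiples of conjugates of $\mathsf T$. Also $\mathsf T^k$ maps $P_{g+k}$ to $P_{g-k}$. So on $V$ we have
$$
\dim\ker\Theta^k\ \ge\ \dim\ker\mathsf T^k\ \ge\ \dim P_{g+k}/P_{g-k}.
$$
On each $H^*(J_m)$, hard Lefschetz gives the opposite inequality
$$
\dim\ker\Theta^k\ \le\ \dim\ker(\gr\Theta)^k\ =\ \dim P_{g+k}/P_{g-k}.
$$
By \eqref{eq:split} and Proposition \ref{prop:macdonald}, the outer terms for $V$ are the sums of those for the $H^*(J_m)$. So equality holds for each $m$, and $\gr\ker\Theta^k=\ker(\gr\Theta)^k$ for all $k$. Thus the primitive vectors in $\gr^P_{g-k}$ lift to vectors of $P_{g-k}$ killed by $\Theta^{k+1}$. Applying powers of $\Theta$ to these lifts gives the grading.
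\end{proof}

\section{The recursion}\label{sec:recursion}

\subsection{Adding and removing points}
Fix $m$. For a subset $\Gamma\subset X$ containing $0$, let $\Gamma^{[l]}\subset X^{[l]}_m$ be the locus of subschemes supported in $\Gamma$, and put $\mathsf H(\Gamma)=\bigoplus_lH_*(\Gamma^{[l]})$.

For compact subpolyhedra $\Gamma'\subset\Gamma$ containing $0$, the set $\Gamma^{[l]}\setminus\Gamma'^{[l]}$ is stratified by the products $\Gamma'^{[l-k]}\times\mathrm{Sym}^k(\Gamma\setminus\Gamma')$ with $k\ge1$. Moreover,
\begin{equation}\label{eq:sym}
H_c^*(\mathrm{Sym}^k(\Gamma\setminus\Gamma'))=\mathrm{Sym}^kH_c^*(\Gamma\setminus\Gamma')
\end{equation}
in the graded sense. In particular, $\mathsf H(\Gamma')=\mathsf H(\Gamma)$ if the inclusion is a homotopy equivalence.

Let $\Gamma_0=X\cap\{|x|\le r_0\}$ and $d=2\tilde g+c-1$. Choose disjoint arcs $A_1,\dots,A_d$ with ends on the boundary of $\Gamma_0$, each starting on the first branch, so that $X\setminus\infty$ deformation retracts onto $\Gamma_0\cup\bigcup A_j$. Put $\Gamma_j=\Gamma_{j-1}\cup A_j$. Then
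$$
\mathsf H(\Gamma_0)=\bigoplus_lH_*(C^{[l]}_m),\qquad \mathsf H(\Gamma_d)=\mathsf H(X\setminus\infty).
$$

Adding a smooth point of $\Gamma$ gives an operator on $\mathsf H(\Gamma)$ that depends only on the component of $\Gamma\setminus0$ containing the point. Let $\mathsf y$ add a point $q_0$ of the first branch. Let $\mathsf y_j$ add the end point of $A_j$, and put $\eta_j=\mathsf y_j-\mathsf y$. These operators commute.

Let $\mathcal R\subset\cX_m^{[l]}\times_\cB\cX_m^{[l-1]}$ be the closure of the set of pairs $(z+q,z)$, where $q\ne0$ is a smooth point outside the support of $z$. The projection $\pi:\mathcal R\to\cX^{[l]}_m$ is a proper map to a smooth variety of the same dimension. It therefore has a trace $R\pi_*\C\to\C$. By base change we get an operator $\partial$ on $\mathsf H(\Gamma)$ that lowers $l$ by one and preserves the homological degree. It is natural in $\Gamma$ and is also defined for pairs.

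Near a point $z+q$ as above, $\mathcal R$ is the disjoint union of the part that removes $q$ and the part that acts on $z$. We can always shrink $\Gamma_j$ away from the added point. Hence
$$
[\partial,\mathsf y]=[\partial,\mathsf y_i]=1 .
$$
It follows that $\mathsf H(\Gamma_j)=\cV_j\otimes\C[\mathsf y]$, where $\cV_j=\ker\partial$. The space $\cV_j=\bigoplus_l\cV_j^l$ is a graded module over $\C[\eta_{j+1},\dots,\eta_d]$.

\begin{lemma}\label{lem:les}
There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\cV_{j-1}^{l-1}\xrightarrow{\ \eta_j\ }\cV_{j-1}^l\to\cV_j^l\to\cV_{j-1}^{l-1}\to\cdots
\end{equation}
in which the third map lowers the homological degree by one.
\end{lemma}

\begin{proof}
Adding a moving point gives a map of pairs $\Gamma_{j-1}^{[l-1]}\times(A_j,\partial A_j)\to(\Gamma_j^{[l]},\Gamma_{j-1}^{[l]})$. It is a homology isomorphism by \eqref{eq:sym}, because $H_c^*$ of an open arc is one-dimensional and odd. This gives the sequence for $\mathsf H$. The isomorphism commutes with $\partial$: shrink $\Gamma_{j-1}$ away from $A_j$, and note that the term removing the moving point vanishes in relative homology. Passing to $\ker\partial$ is exact.
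\end{proof}

Normalize the Abel-Jacobi maps at $q_0$, so that they commute with $\mathsf y$.

\begin{lemma}\label{lem:rennemo}
The Abel-Jacobi maps identify $\cV_d$ with $H_*(J_m)$, and $\cV_d^{>k}$ with the annihilator of $P_k$.
\end{lemma}

\begin{proof}
Let $K_k$ be the analogue of $K^m(\cX^{[k]})$ for the curves $\cX\setminus\infty$, over a small ball. There is a Gysin triangle
$$
K^m(\cX^{[k-1]})[-2]\to K^m(\cX^{[k]})\to K_k ,
$$
which also shows that the stalks of $K_k$ are the cohomology groups of the fibers. For $l\ge2g$ the Abel-Jacobi map on $(\cX\setminus\infty)^{[l]}$ is an affine bundle, so $K_l=K^m(\cJ)$. This gives the first claim.

The transposes $\partial^*$ and $\mathsf y^*$ are morphisms between the $K_k$, and $[\partial,\mathsf y]=1$ on every fiber. So $(\mathsf y^*)^{l-k}(\partial^*)^{l-k}$ is an automorphism of $K_k$. The split surjection $(\mathsf y^*)^{l-k}:K^m(\cJ)\to K_k$ factors through $K^m(\cX^{[k]})$, so the triangle splits. Proposition \ref{prop:macdonald} now shows that $p(K_k;s)$ is the part of $p(K^m(\cJ);s)$ of degree at most $k$. Hence $(\partial^*)^{l-k}$ maps the stalk of $K_k$ isomorphically onto $P_k$. The annihilator of its image is $\ker\partial^{l-k}=\bigoplus_{i>k}\mathsf y^{l-i}\cV_d^i$.
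\end{proof}

\subsection{The initial condition}
Transport the Hodge grading of $\cM'_m$ to $J_m$ by \eqref{eq:product}. We call the Hodge degree plus $\binom m2$ the \emph{shifted degree}.

\begin{proposition}\label{prop:initial}
One has $H^1(J)=H^1(\Gamma_d)=\mathsf L$, and these classes vanish on $\Sp$. For every $l$, the part of $H_*(J_m)$ of shifted degree at most $l$ is complementary to $\cV_d^{>l}$.
\end{proposition}

\begin{proof}
First let $m=0$. The stalks of $I_i$ lie in degrees $\ge i$, so $H^k(J)=P_kH^k(J)$. By Lemma \ref{lem:rennemo}, $H_k(J)=H_k(\Gamma_d^{[k]})$. Thus $H^1(J)=H^1(\Gamma_d)$ has dimension $d$ and equals $\mathsf L$. The part of $\Sp$ of a given index is connected \cite{KL}, and up to homotopy it is a $\Z^d$-covering of $J$. So $H^1(J)$ vanishes on it.

The punctual Hilbert schemes of $0$, $1$ and $2$ points are a point, a point and $\PP^1$. The sequences of Lemma \ref{lem:les} then give $\dim H^2(J)\le1+\binom d2$. By Proposition \ref{prop:lefschetz}(b), $H^2(J)=\C\omega\oplus\wedge^2\mathsf L$. Write $\Theta=a\omega+\xi$. The ample class $\Theta$ is nonzero on the line $C^{[2]}_0\subset\Sp$, so $a\ne0$. It is nondegenerate on the abelian variety of direct images of line bundles on $\widetilde X$, which corresponds to $\TT$.

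By Proposition \ref{prop:lefschetz}(c) and \eqref{eq:springer}, for any $m$ the shifted grading on $H^*(J_m)$ is Lefschetz for $\Theta$ with center $g$. So is the grading of Theorem \ref{thm:splitting}. The two gradings therefore define the same decreasing filtration. Hence the part of shifted degree greater than $l$ is complementary to $P_l$. Take annihilators and use Lemma \ref{lem:rennemo}.
\end{proof}

\subsection{Cutting the loops}
Let $\theta_1,\dots,\theta_d\in\mathsf L$ be dual to the arcs. Let $\cL_j$ be the local system on $J$ with fiber $\C[[\lambda_{j+1},\dots,\lambda_d]]$ and monodromy $\exp(\sum_{i>j}\lambda_i\theta_i)$. Put
$$
\cU_j=H_*(J_m,\cL_j)=H_*(\cM'_m,\cL_j).
$$
As in Section \ref{sec:braid}, $\cU_j$ is the product of its pieces of given shifted degree, and these degrees are bounded below. The coefficient sequence gives a graded long exact sequence
\begin{equation}\label{eq:wang}
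\cdots\to\cU_{j-1}\xrightarrow{\ \lambda_j\ }\cU_{j-1}\to\cU_j\to\cU_{j-1}\to\cdots .
\end{equation}
We may replace $\lambda_j$ here by $e^{\lambda_j}-1$ without changing the other maps, since their ratio is a unit that acts as $1$ on the kernel.

For $m=0$, the space $\Gamma_j^{[l]}$ is connected. By Lemma \ref{lem:les}, its first homology is spanned by classes from the punctual Hilbert scheme and by loops of a single point. So by Proposition \ref{prop:initial}, $\cL_j$ is trivial on it. We trivialize it at $lq_0$, and pull the trivialization back for other $m$. This defines Abel-Jacobi maps $\alpha_j:\mathsf H(\Gamma_j)\to\cU_j$ with $\alpha_j\mathsf y=\alpha_j$.

Moving the added point along $A_i$ gives $\alpha_j\eta_i=(e^{\lambda_i}-1)\alpha_j$ for $i>j$, for a suitable choice of signs of the $\theta_i$. The homotopy along $A_j$ is exactly the map of pairs used in Lemma \ref{lem:les}. So the $\alpha_j$ map the sequence \eqref{eq:les} to the sequence \eqref{eq:wang}.

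Let $\widehat\cV_j=\prod_l\cV_j^l$.

\begin{theorem}\label{thm:recursion}
For all $j$, the map $\alpha_j$ induces an isomorphism $\widehat\cV_j\cong\cU_j$. For every $l$, the part $\cU_j^{\le l}$ of shifted degree at most $l$ maps isomorphically to $\widehat\cV_j/\widehat\cV_j^{>l}$.
\end{theorem}

\begin{proof}
For $j=d$ this is Lemma \ref{lem:rennemo} and Proposition \ref{prop:initial}. We pass from $j$ to $j-1$. Since $\cV_{j-1}/\eta_j$ embeds in $\cV_j$, the graded Nakayama lemma shows inductively that $\cV_{j-1}$ is finitely generated. So $\widehat\cV_{j-1}$ is its completion, and $\alpha_{j-1}$ extends to it.

Suppose that $\alpha_{j-1}$ is bijective in homological degree $k-1$. By the two long exact sequences, in degree $k$ it is bijective on the cokernel of $\eta_j$ and surjective on the kernel of $\eta_j$. By Nakayama's lemma it is surjective. By the snake lemma its kernel is divisible by $\eta_j$, hence zero. The first claim follows by induction on $k$.

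Write $\cV_j^{\le l}=\widehat\cV_j/\widehat\cV_j^{>l}$. We have a commutative diagram
$$
\begin{array}{ccccccccc}
\cU_j^{\le l}&\to&\cU_{j-1}^{\le l-1}&\xrightarrow{\lambda_j}&\cU_{j-1}^{\le l}&\to&\cU_j^{\le l}&\to&\cU_{j-1}^{\le l-1}\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\cV_j^{\le l}&\to&\cV_{j-1}^{\le l-1}&\xrightarrow{\lambda_j}&\cV_{j-1}^{\le l}&\to&\cV_j^{\le l}&\to&\cV_{j-1}^{\le l-1}.
\end{array}
$$
The top row is exact because \eqref{eq:wang} is graded. The bottom row is exact because \eqref{eq:les} is graded and $\lambda_j=\log(1+\eta_j)$ is $\eta_j$ times an invertible power series in $\eta_j$. All terms vanish for $l\ll0$. The second claim follows from the five lemma, by induction on $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $k'=k+m(m-1)$. By the K\"unneth formula, $\cU_0=H_*(\cM_m,\cL)$. We use in turn Theorem \ref{thm:recursion} for $j=0$ together with \eqref{eq:springer}, Proposition \ref{prop:symmetry}, and \eqref{eq:slice}:
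\begin{align*}
\dim H_k(C^{[l]}_m)&=\sum_{i\le l}\dim\Hom_W\big(\wedge^m,H_{k'}(\wM,\cL)_{(i)}\big)\\
&=\dim\Hom_W\big(\wedge^m,H_{T^w,c}^{2N_0+2\delta+2l-k'}(\wM)_{(N_0+l)}\big)\\
&=\dim\Hom_W\big(\wedge^m,H_{G,c}^{2N_0+2l+\ell-k'}(\widetilde Z)_{(N_0+l)}\big).
\end{align*}
The sum over $i$ comes from the powers of $\mathsf y$. In the second line it is absorbed by the scalars in $T^w$, which act trivially. By Proposition \ref{prop:HHH}, the last line is $\dim\HHH^{m,\ell-k',l}(\beta)$.
\end{proof}

\begin{corollary}
The Betti numbers of all $C^{[l]}_m$ depend only on the link of $C$. The Khovanov-Rozansky homology of this link lies in homological degrees of one parity if and only if no $C^{[l]}_m$ has odd cohomology.
\end{corollary}

\section{Examples}\label{sec:examples}

\begin{example}
Let $C$ be the cusp $y^2=x^3$, so that $\beta=\sigma_1^3$. The variety $C_0^{[l]}$ is a point for $l\le1$ and is homeomorphic to $S^2$ for $l\ge2$. The variety $C_1^{[l]}$ is a point, a sphere, or a wedge of two spheres for $l=0$, $l=1$, or $l\ge2$. The variety $C_2^{[l]}$ is a point for $l\ge1$. Theorem \ref{thm:main} gives
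$$
\sum a^mT^hq^l\dim\HHH^{m,h,l}=\frac{(1+a)(T^3+q^2T+aqT)}{1-q},
$$
which is the homology of the trefoil.
\end{example}

\begin{example}
Let $C=\{x^M=y^N\}$ for arbitrary $M,N$. In the variables of \cite{GMV} one has $T^2=qt$, and the Poincar\'e series of the torus link is the Hogancamp-Mellit series $R_{0^M,0^N}$. After matching the lowest terms, the theorem reads
$$
\sum_{k,l,m}q^la^m(qt)^{-k/2-\binom m2}\dim H^k(C^{[l]}_m)=R_{0^M,0^N}(q,t,a).
$$
At $a=0$ the right side is $c_{M,N}(q,t)/(1-q)$, up to a power of $t$. For the node, $C_0^{[l]}$ is a chain of $l-1$ lines when $l\ge2$. The left side at $a=0$ is then
$$
\frac1{1-q}+\frac{qt^{-1}}{(1-q)^2},
$$
in agreement with the computation for $(M,N)=(2,2)$ in \cite{GMV}.
\end{example}

\end{document}
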